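\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\sF}{\mathscr F}
\newcommand{\sP}{\mathscr P}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{A classification of solitary water waves with constant vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine all two-dimensional solitary gravity waves with constant vorticity $\omega$ in finite depth whose surface is regular and free of stagnation. Overhanging profiles, critical layers and interior stagnation points are allowed, and nothing is assumed about symmetry, sign or rate of decay. A wave whose crest lies at height $H$ above the bed, with relative fluid speed $q$ there, exists if and only if $q^2<(g+\omega q)H$. This wave is unique and depends analytically on the data. It is a supercritical, symmetric and monotone wave of elevation. Up to scaling and translation, the solitary waves therefore form one connected analytic surface. As $g\to0$, the waves with $4N<\omega H/q<4(N+1)$ develop a tower of $N$ disks.
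\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Solitary waves on a current of constant vorticity take a remarkable variety of forms. Computations show long shallow humps, waves approaching a corner, waves with an eddy beneath the crest, overhanging waves, and waves carrying one or several nearly circular bodies of fluid \cite{TP88,VB94,VB95}. Some of these families appear not to be connected to small-amplitude waves.

The existence theory reaches parts of this picture. Haziot and Wheeler \cite{HW} constructed global curves of solutions which start from small amplitude and are allowed to overturn. D\'avila, del Pino, Musso and Wheeler \cite{DPMW} obtained overhanging waves for weak gravity by gluing a disk to a strip. Neither method says which waves exist for given data, how many there are, or whether the different families are related.

This paper answers these questions. The key is to label a wave by data at its crest, and not by its speed and depth at infinity. In these coordinates the set of all solitary waves is an explicit region, and each point of the region carries exactly one wave.

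\subsection{Presentation of the problem}
In a frame moving with the wave, the fluid occupies a domain $\Omega$ in the $(X,Y)$-plane between the bed $Y=0$ and a free surface $\cS$. The velocity $(U,V)$ and pressure $P$ satisfy
\begin{equation}\label{euler}
U_X+V_Y=0,\quad UU_X+VU_Y=-P_X,\quad UV_X+VV_Y=-P_Y-g,\quad U_Y-V_X=\omega
\end{equation}
in $\Omega$, where $g>0$ and $\omega\in\R$ are constants. The velocity is continuous on $\overline\Omega$ and tangent to $\partial\Omega$, and $P$ is constant on $\cS$.

Let $\cR=\{\zeta=x+iy:0<y<1\}$, with top $\Gamma$ and bottom $B$. By a \emph{solitary wave} we mean a solution with the following properties, for some depth $d>0$, speed $c>0$ and exponent $\beta\in(0,1)$.
\begin{enumerate}[label=(\roman*)]
\item $\Omega$ is the image of $\cR$ under a conformal map $z=\xi+i\eta$ which is injective on $\overline\cR$ and takes $B$ to the bed and $\Gamma$ to $\cS$. The derivative $z'\in C_b^\beta(\overline\cR)$ has no zeros, and $z'\to d$ as $|x|\to\infty$.
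\item $(U,V)\ne0$ on $\cS$, and $(U,V)\to(c+\omega(Y-d),0)$ uniformly as $|X|\to\infty$.
\item $\cS$ is not flat.
\end{enumerate}
Condition (i) describes an embedded, uniformly $C^{1+\beta}$ surface which flattens out at height $d$. The surface need not be a graph. The Froude number is $F=c/\sqrt{gd}$ and the dimensionless vorticity is $\gamma=\omega d/c$. We identify waves that differ by a horizontal translation.

We shall see that $\cS$ has exactly one highest point, the \emph{crest}. Write $H$ for its height above the bed and $q>0$ for the fluid speed there. We call $(g,\omega,q,H)$ the \emph{data} of the wave.

\subsection{Statement of the main results}

\begin{theorem}[Classification]\label{thm:main}
Let $g,q,H>0$ and $\omega\in\R$. A solitary wave with data $(g,\omega,q,H)$ exists if and only if
\begin{equation}\label{crit}
q^2<(g+\omega q)H,
\end{equation}
and it is then unique. The depth $d$ and the elevation $\eta(\cdot,1)-d$ are real-analytic functions of the data, the latter with values in the Sobolev space $W^{4,2}(\R)$. If the data tend to a point with $g,q,H>0$ at which equality holds in \eqref{crit}, then the amplitude $H-d$ tends to zero.
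\end{theorem}

After scaling, the solitary waves thus correspond bijectively to the points of the sector
\[
\hat\alpha>0,\qquad \hat\alpha+\hat\gamma>1,\qquad\text{where } \hat\alpha=gH/q^2,\quad \hat\gamma=\omega H/q .
\]
In particular there are no isolated families and no symmetry-breaking bifurcations. Every solitary wave, including the overhanging waves of \cite{DPMW}, is joined to waves of arbitrarily small amplitude by an analytic arc of solitary waves. To find such an arc, fix $g,\omega,q$ and decrease $H$. The curves of \cite{HW} lie in level sets of the analytic function $\gamma$ on the sector.

The first step of the proof is a qualitative result.

\begin{theorem}[Supercriticality and symmetry]\label{thm:qual}
Every solitary wave satisfies $1/F^2<1-\gamma$, and its surface lies strictly above $Y=d$. After a translation, the wave is symmetric about $X=0$, and the height decreases strictly along $\cS$ on either side of the crest.
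\end{theorem}

Haziot and Wheeler proved this bound on $F$ for waves of elevation, and asked whether that hypothesis is needed \cite[Theorem 1.2 and Section 1.4]{HW}. Theorem~\ref{thm:qual} shows that it is not. In particular no solitary wave has a critical layer at infinity.

Our last result locates the waves with several disks in the sector.

\begin{theorem}[Weak gravity]\label{thm:tower}
Fix $\omega,q>0$ and an integer $N\ge1$. Set $\rho=2q/\omega$, and fix $H$ with $2N\rho<H<2(N+1)\rho$. Let $\mathcal T$ be the union of the circles of radius $\rho$ centered at $(0,H-(2j-1)\rho)$, $1\le j\le N$. Let $\cS_g$ be the surface of the wave with data $(g,\omega,q,H)$ and crest on $X=0$. Then for every $h\in(H-2N\rho,H)$,
\[
\cS_g\cap\{Y\ge h\}\longrightarrow\mathcal T\cap\{Y\ge h\}\qquad\text{in the Hausdorff distance as } g\to0 .
\]
\end{theorem}

We do not treat extreme waves, for which $q=0$, and we do not count the waves with prescribed $F$ and $\gamma$. Uniqueness fails in those parameters even without vorticity \cite{Plo}.

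\subsection{Historical considerations}
Small irrotational solitary waves were constructed in \cite{FH,Beale} and large ones in \cite{AT81}. Craig and Sternberg \cite{CS} proved that supercritical waves are symmetric and monotone. For unidirectional flows with vorticity, symmetry is due to Hur \cite{Hur}, and large-amplitude existence and bounds on the Froude number to Wheeler \cite{W13,W15}. Kozlov, Lokharu and Wheeler \cite{KLW} then excluded subcritical waves. These rotational results use the stream function as a coordinate, which is impossible once the flow reverses.

Constantin and V\u arv\u aruc\u a \cite{CV} treated constant vorticity by conformal mapping. Together with Strauss they obtained global periodic branches, using an equation of Babenko type \cite{Bab,CSV16}, and showed that the downstream branches do not overturn \cite{CSV21}. The solitary counterpart is \cite{HW}, which was extended to general vorticity in \cite{CWZ}. Solitary waves with an eddy appear in \cite{KKL}. Overhanging periodic waves were found by perturbation in \cite{HuW}, and recently along one global branch by a computer-assisted argument \cite{CH}. The construction in \cite{DPMW} produces a single disk, and leaves open the stacks of disks computed in \cite{VB95}.

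Much less is known about uniqueness. Kobayashi \cite{Kob} gave a computer-assisted result for irrotational periodic waves in deep water. We know of no published uniqueness theorem for solitary water waves beyond small amplitude.

\subsection{Outline of the paper}
Section~\ref{s:form} encodes a wave in three holomorphic functions related by a quadratic identity. One of them is a relative of the flow force flux functions of \cite{KLW,HW}. In Section~\ref{s:froude} we evaluate this identity on the bed. Supercriticality then follows from the Cauchy--Schwarz inequality, with no asymptotic analysis.

Section~\ref{s:nodal} proves symmetry by moving planes \cite{Serrin,CS}, and then uniqueness. Two waves with the same data touch at the crest. A nodal domain of the difference of their stream functions cuts off a cap below the crest, and sliding \cite{BN} inside this cap gives a contradiction. Nodal domains also play a central role in the uniqueness theory for model equations \cite{FL}. Section~\ref{s:lin} uses the linear version of the argument to show that every wave is nondegenerate.

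Section~\ref{s:reg} proves compactness. Gravity yields a Caccioppoli inequality which keeps the conformal map from concentrating, and the balance of vertical momentum keeps $d$ away from zero. Section~\ref{s:exist} proves Theorem~\ref{thm:main} by the method of continuity. It then proves Theorem~\ref{thm:tower} by a bubbling analysis in the style of \cite{SU}, using a holomorphic differential modeled on Hopf's \cite{Hopf}.

\subsection{Notation}
The subscript $b$ indicates that a H\"older norm is finite on the whole domain, and $n$ is the outward unit normal on $\cS$. In strip-like domains, the maximum principle includes its Phragm\'en--Lindel\"of form. Besides textbook elliptic theory, we quote two results.
\begin{enumerate}[label=(\Alph*)]
\item\label{q:exist} At least one solitary wave exists, namely a small irrotational one \cite{FH,Beale}.
\item\label{q:an} Suppose that $\Psi$ is $C^2$ up to a $C^1$ boundary arc, that $\Delta\Psi$ is constant, and that $\Psi=0$ and $|\nabla\Psi|^2=Q-2gY>0$ on the arc. Then the arc is analytic, and $\Psi$ continues analytically across it \cite{KN}.
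\end{enumerate}

\section{Formulation}\label{s:form}

\subsection{Stream function formulation}
Write $U=-\Psi_Y$ and $V=\Psi_X$. By Bernoulli's law, the problem is equivalent to
\begin{equation}\label{stream}
-\Delta\Psi=\omega\ \text{ in }\Omega,\qquad \Psi=m\ \text{ on }Y=0,\qquad \Psi=0,\quad E=\tfrac12Q\ \text{ on }\cS,
\end{equation}
where $E=\frac12|\nabla\Psi|^2+gY$, the flux $m$ is constant, and $Q=c^2+2gd=q^2+2gH$. The laminar flows with the same $g,\omega,Q$ are
\[
\Psi^h(Y)=c_h(h-Y)-\tfrac12\omega(h-Y)^2,\qquad c_h=\sqrt{Q-2gh},\qquad 0<h<Q/2g .
\]
Set $m(h)=\Psi^h(0)$. At infinity $\Psi\to\Psi^d$, so $m=m(d)$. We have
\begin{equation}\label{dh}
\partial_h\Psi^h(Y)=\big(c_h^2-(g+\omega c_h)(h-Y)\big)/c_h .
\end{equation}
Put $b=g+\omega c$. Then supercriticality reads $bd<c^2$, or $m'(d)>0$, while \eqref{crit} reads $m'(H)<0$.

\begin{lemma}\label{l:lam}
If $m'(h)>0$, then $\partial_h\Psi^h>0$ for $0\le Y\le h$. If $m'(h_0)\ge0$, then $m'>0$ on $(0,h_0)$.
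\end{lemma}
\begin{proof}
The function \eqref{dh} is affine in $Y$, with end values $m'(h)$ and $c_h$. For $\omega\ge0$, the function $m'=c_h-gh/c_h-\omega h$ is strictly decreasing. For $\omega<0$, the same is true of $c_hm'/h=c_h^2/h-g-\omega c_h$.
\end{proof}

\subsection{Conformal mapping}
For $f\in C_b^{1+\beta}(\R)$, let $\cE f$ be the bounded harmonic function in $\cR$ which equals $f$ on $\Gamma$ and $0$ on $B$. The function $\cD f=(\partial_y+i\partial_x)\cE f$ is holomorphic, with boundary values
\[
\cD f=\Lambda f+if'\ \text{ on }\Gamma,\qquad \cD f=K*f\ \text{ on }B .
\]
Here $K(t)=\frac\pi4\sech^2(\pi t/2)$ has integral $1$. The operator $\Lambda$ has symbol $k\coth k$, so that
\begin{equation}\label{Lam}
\Lambda f(x)=f(x)+\mathrm{p.v.}\!\int J(x-x')\big(f(x)-f(x')\big)\,dx',\qquad J(t)=\frac{\pi}{4\sinh^2(\pi t/2)}\le\frac1{\pi t^2}.
\end{equation}
Let $w=\eta(\cdot,1)-d$ be the elevation and $s=\sqrt{c^2-2gw}$ the speed on the surface. Introduce the polynomials
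\[
p(t)=ct+\tfrac12\omega t^2,\qquad r(t)=bt^2+\tfrac13\omega^2t^3,\qquad\text{which satisfy } p'(w)^2-r'(w)=s^2 .
\]
We normalize $z(0)=0$. The function $\Psi-\Psi^d$ is harmonic, vanishes on the bed, and equals $p(w)$ on $\cS$. Hence $z$, $\psi=\Psi\circ z$ and $G=-\psi_y|_\Gamma$ are determined by $w$:
\begin{equation}\label{zpsi}
z'=d+\cD w,\qquad \psi=\cE p(w)-p(\eta-d),\qquad G=p'(w)(d+\Lambda w)-\Lambda p(w).
\end{equation}
On $\Gamma$, the product $(U-iV)z'$ equals $G$. It never vanishes and is positive at infinity, so
\begin{equation}\label{bern}
G=s|z'|,\qquad U-iV=s\,\overline{z'}/|z'|\qquad\text{on }\Gamma .
\end{equation}
The function $W=U-iV-\omega(Y-d)$ is holomorphic and real on the bed. We regard it as a function on $\cR$.

\begin{lemma}\label{l:hol}
Every solitary wave satisfies $(c-W)z'=\cD p(w)$ and $(c-W)^2z'=\cD r(w)$. In particular
\begin{equation}\label{bed}
\big(K*p(w)\big)^2=(d+K*w)\;K*r(w).
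\end{equation}
\end{lemma}
\begin{proof}
For the first identity, apply $\partial_y+i\partial_x$ to $\Psi-\Psi^d$. On $\Gamma$ we have $c-W=p'(w)-(U-iV)$, so \eqref{bern} gives
\[
(c-W)^2z'=p'(w)^2z'-2p'(w)G+s^2\overline{z'} .
\]
The imaginary part is $r'(w)w'$. Thus the two sides of the second identity are bounded and holomorphic, have the same imaginary part on $\partial\cR$, and vanish at infinity. They therefore agree. Restricting to $B$ gives \eqref{bed}.
\end{proof}

With $m_k=K*w^k$, the identity \eqref{bed} expands to
\begin{equation}\label{mom}
c^2m_1^2-bd\,m_2=g\,m_1m_2+\omega^2\big(\tfrac13dm_3+\tfrac13m_1m_3-\tfrac14m_2^2\big).
\end{equation}

\subsection{An equation on the surface}
Now let $c,d>0$, and let $w\in C_b^{1+\beta}$ be any function with $w,w'\to0$ at infinity. Define $z,\psi,G$ by \eqref{zpsi}, and set
\[
\sF=2p'(w)\Lambda p(w)-r'(w)(d+\Lambda w)-\Lambda r(w),\qquad \Xi=z'\,\cD r(w)-\big(\cD p(w)\big)^2 .
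\]
On $\Gamma$ we have $\cD p(w)=p'z'-G$ and $\cD r(w)=p'^2z'-2p'G+s^2\overline{z'}-\sF$. Hence
\begin{equation}\label{Xi}
\Xi=s^2|z'|^2-G^2-\sF z'\qquad\text{on }\Gamma .
\end{equation}

\begin{lemma}\label{l:bab}
Every solitary wave satisfies $\sF=0$. Conversely, suppose that $\sF=0$, $w\not\equiv0$ and $s^2>0$, and that $z$ is injective with $z'\ne0$ on $\overline\cR$. Then $\psi\circ z^{-1}$ is the stream function of a solitary wave.
\end{lemma}
\begin{proof}
A solitary wave has $\Xi=0$ and $G=s|z'|$, so $\sF=0$ by \eqref{Xi}. Conversely, if $\sF=0$, then $\Xi$ is real on $\partial\cR$ and vanishes at infinity, so $\Xi\equiv0$. Thus $G^2=s^2|z'|^2$, which is the last condition in \eqref{stream}. The remaining conditions hold by construction.
\end{proof}

The equation $\sF=0$ is a form of the Babenko-type equation of \cite{CSV16}. To exhibit its structure, let
\[
I_k(x)=\mathrm{p.v.}\!\int J(x-x')\big(w(x)-w(x')\big)^k\,dx',\qquad L(t)=2(c^2-bd)t-(3g+\omega^2d)t^2-\tfrac13\omega^2t^3 .
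\]
Inserting the Taylor expansions of $p$ and $r$ about $w(x)$ into \eqref{Lam}, we find
\begin{align}
G&=cd+\omega dw+\tfrac12\omega(w^2+I_2),\label{G}\\
\sF&=2s^2I_1+gI_2-\tfrac13\omega^2I_3+L(w).\label{F}
\end{align}
The function $a(u,v)=2(c^2-g(u+v))(u-v)-\frac13\omega^2(u-v)^3$ is antisymmetric, and
\[
2(c^2-2gu)(u-v)+g(u-v)^2-\tfrac13\omega^2(u-v)^3=a(u,v)-g(u-v)^2 .
\]
So $\sF=0$ implies, for every compactly supported Lipschitz function $\varphi$,
\begin{equation}\label{weak}
\int\varphi\,\big(gI_2-L(w)\big)\,dx=\frac12\iint J(x-x')\,a\big(w(x),w(x')\big)\big(\varphi(x)-\varphi(x')\big)\,dx\,dx' .
\end{equation}

\subsection{Regularity}

\begin{lemma}\label{l:reg}
Let $w\in C_b^{1+\beta}$ solve $\sF=0$, where $|w|,c,d,g,|\omega|$ and $1/s$ are at most $M$. Let $0<\lambda\le1$. If $|w'|\le M/\lambda$ on $[x_0-2\lambda,x_0+2\lambda]$, then $|w^{(k)}|\le C(k,M)\lambda^{-k}$ on $[x_0-\lambda,x_0+\lambda]$ for all $k$.
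\end{lemma}
\begin{proof}
The function $\tilde w(t)=w(x_0+\lambda t)$ satisfies \eqref{F} with $L$ replaced by $\lambda L$ and $J$ by $J_\lambda(t)=\lambda^2J(\lambda t)$. The difference $J_\lambda-1/(\pi t^2)$ is smooth, and it and its derivatives are bounded in $L^1$ uniformly in $\lambda$. Up to terms which are locally as regular as $\tilde w$, we may therefore replace $I_1$ by the Dirichlet-to-Neumann operator of the half-plane. In $I_2$ and $I_3$, we may likewise integrate over a short interval only.

The difference $\delta_tf=f-f(\cdot-t)$ satisfies
\[
|\delta_tf(x)-\delta_tf(x')|\le2[f]_\theta\min(|t|,|x-x'|)^\theta,\qquad 0<\theta\le1,
\]
where $[f]_\theta$ is the H\"older seminorm. Each term in a derivative of $I_2$ or $I_3$ contains at least two such differences. It follows that $I_2$ and $I_3$ are locally $C^{\theta'}$ for all $\theta'<1$ if $\tilde w$ is Lipschitz. They are locally $C^{j+\theta'}$ for all $\theta'<\theta$ if $\tilde w$ is $C^{j+\theta}$ with $j\ge1$. Now solve \eqref{F} for $I_1$. The local Schauder estimate for the Neumann problem gains one derivative, and we iterate on shrinking intervals.
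\end{proof}

Thus for a solitary wave all derivatives of $w$ are bounded, and by interpolation they vanish at infinity. The derivatives of $\Psi$ converge to those of $\Psi^d$. By \ref{q:an}, the surface is analytic and $\Psi$ continues analytically across $\partial\Omega$.

\section{Bounds on the Froude number}\label{s:froude}

Throughout this section we fix an arbitrary solitary wave.

\begin{lemma}\label{l:weaksup}
We have $bd\le c^2$.
\end{lemma}
\begin{proof}
We may assume $b>0$. We first claim that
\begin{equation}\label{rpos}
r(w)\ge\delta w^2\qquad\text{for some }\delta>0 .
\end{equation}
Otherwise $\omega\ne0$, and $w$ attains a minimum $w(x_0)\le-3b/\omega^2$. Then $r(w(x_0))\le0$ and $r(w)\ge r(w(x_0))$ everywhere. So the nonconstant harmonic function $\cE r(w)$ attains its minimum at $(x_0,1)$, and $\Lambda r(w)(x_0)<0$ by Hopf's lemma. At a lowest point of $\cS$, however, the fluid lies below the surface. There $z'>0$ and $V=0$, so $\Lambda r(w)=(c-W)^2z'\ge0$. This contradiction proves \eqref{rpos}.

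Let $\ep>0$ be small and set $\kappa=(c+|\omega|\ep)^2/(b-\omega^2\ep)$. Where $|w|\le\ep$ we have $p(w)^2\le\kappa r(w)$, and by \eqref{rpos} we have $p(w)^2\le C^2r(w)$ everywhere. The Cauchy--Schwarz inequality gives
\[
|K*p(w)|\le\Big(\sqrt\kappa+C\big(K*1_{\{|w|>\ep\}}\big)^{1/2}\Big)\big(K*r(w)\big)^{1/2}.
\]
Insert this in \eqref{bed} and cancel $K*r(w)>0$. The set $\{|w|>\ep\}$ is bounded, so letting $x\to\infty$ gives $d\le\kappa$. Finally let $\ep\to0$.
\end{proof}

For negative vorticity we use an auxiliary function of the kind introduced by Duffin \cite{Duf} for the biharmonic equation,
\[
\Theta=-\psi_y+\tfrac12\omega(1-y)|z'|^2 .
\]
Note that $\Delta\psi=-\omega|z'|^2$, that $\psi$ is constant on $\Gamma$ and on $B$, and that $|z'|^2$ is even across $B$. Hence
\begin{equation}\label{Theta}
\Delta\Theta=2\omega(1-y)|z''|^2\ \text{ in }\cR,\qquad\Theta_y=\tfrac12\omega|z'|^2\ \text{ on }\Gamma\cup B,\qquad\Theta=G\ \text{ on }\Gamma .
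\end{equation}

\begin{lemma}\label{l:pos}
We have $\Psi>0$ in $\Omega$. If $\omega<0$, then $\Theta>0$ in $\overline\cR$.
\end{lemma}
\begin{proof}
If $\omega\ge0$, then $\omega d<c$ by Lemma~\ref{l:weaksup}. So $m=cd-\frac12\omega d^2>0$. Since $\Psi$ is bounded and superharmonic, it is positive.

If $\omega<0$, then $\Theta$ is superharmonic and positive on $\Gamma$. At infinity it tends to $cd-\frac12\omega d^2(1-y)>0$. It has no minimum on $B$, because $\Theta_y<0$ there. Thus $\Theta>0$. It follows that $\psi_y<0$, and so $\psi>0$.
\end{proof}

\begin{proposition}\label{p:super}
We have $w>0$ and $bd<c^2$.
\end{proposition}
\begin{proof}
If $w>0$ fails, then $\cS$ has a lowest point $Z$, at a height $h\le d$. The function $\Psi-\Psi^h$ is bounded and harmonic in the strip $0<Y<h$. It is nonnegative on $Y=h$ by Lemma~\ref{l:pos}. On the bed it equals $m(d)-m(h)$, which is nonnegative by Lemmas~\ref{l:lam} and \ref{l:weaksup}. It vanishes at $Z$ together with its gradient, since both flows have speed $c_h$ there. By Hopf's lemma $\Psi\equiv\Psi^h$, so the surface is flat. This is excluded, and hence $w>0$.

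Now $m_1m_3\ge m_2^2$, so the right side of \eqref{mom} is positive. As $m_1^2\le m_2$, this gives $bd<c^2$.
\end{proof}

\begin{proposition}\label{p:nec}
The data satisfy \eqref{crit}.
\end{proposition}
\begin{proof}
Suppose that $m'(H)\ge0$. By Lemma~\ref{l:lam}, $m(H)>m(d)$ and $\Psi^H(Y)=\int_Y^H\partial_h\Psi^h(Y)\,dh\ge0$ for $0\le Y\le H$. So the harmonic function $\Psi^H-\Psi$ is positive in $\Omega$. At a highest point of $\cS$ it vanishes together with its gradient, which contradicts Hopf's lemma.
\end{proof}

\section{Nodal analysis}\label{s:nodal}

From now on we extend stream functions by zero to the half-plane $Y\ge0$. The extension is continuous, and in $Y>0$ it is positive exactly on $\Omega$.

\subsection{Comparison principles}

\begin{lemma}[Touching]\label{l:touch}
Let $\Psi_1,\Psi_2$ be solitary waves with the same $g,\omega,Q$. Suppose that $\Psi_2\le\Psi_1$ near a point $Z\in\Omega_2\cup\cS_2$, with equality at $Z$. Then $\Psi_1\equiv\Psi_2$.
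\end{lemma}
\begin{proof}
Near $Z$ we have $\Omega_2\subset\Omega_1$, and $\Psi_1-\Psi_2\ge0$ is harmonic in $\Omega_2$. If $Z\in\cS_2$, then the two surfaces are tangent at $Z$, and the gradients agree there by \eqref{stream}. By the strong maximum principle or Hopf's lemma, $\Psi_1=\Psi_2$ on a component $O$ of $\Omega_1\cap\Omega_2$. By positivity, $\partial O$ meets neither $\Omega_1$ nor $\Omega_2$. Hence $O=\Omega_1=\Omega_2$.
\end{proof}

We also use an elementary case of Serrin's corner lemma.

\begin{lemma}[Corners]\label{l:corner}
Let $v$ be harmonic near $Z$, and strictly of one sign in a corner bounded by two $C^1$ arcs which meet at $Z$ at a right angle. Then $v$ does not vanish to third order at $Z$.
\end{lemma}
\begin{proof}
A nonzero homogeneous harmonic polynomial of degree at least three changes sign in every open quadrant. Apply this to the leading Taylor term of $v$.
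\end{proof}

On $\cS$ we have $\nabla\Psi=-sn$, and $\nabla E$ is normal. For $v_0=-\Psi_X$, the identity $E_X=\nabla\Psi\cdot\nabla\Psi_X$ therefore gives
\begin{equation}\label{robin}
\partial_nv_0=\sigma v_0\ \text{ on }\cS,\qquad\text{where }\sigma=s^{-2}\partial_nE\to b/c^2\ \text{ as }|X|\to\infty .
\end{equation}
Using Proposition~\ref{p:super}, fix $\ep>0$ with $b(d+\ep)<c^2$, and set $\phi=Y+\ep$. Let $\Psi_\lambda(X,Y)=\Psi(2\lambda-X,Y)$ be the reflected wave, with domain $\Omega_\lambda$, and let $u_\lambda=\Psi-\Psi_\lambda$.

\begin{lemma}[Far field]\label{l:far}
There is $R$, independent of $\lambda$, such that $u_\lambda/\phi$ has no positive local maximum in $\{|X|\ge R,\ Y>0\}$.
\end{lemma}
\begin{proof}
Suppose that it has a local maximum $k>0$ at $Z$. Then $Z\in\Omega$. If also $Z\in\Omega_\lambda$, then $u_\lambda=k\phi$ on a component $O$ of $\Omega\cap\Omega_\lambda$. Then $\partial O$ avoids both $\cS$ and the bed, where $u_\lambda\le0$. The first fact forces $O=\Omega_\lambda$, which contradicts the second.

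So $Z\notin\Omega_\lambda$, and hence $Z$ lies above $Y=d$. Near $Z$ we have $\Psi-k\phi\le\Psi_\lambda$, and both sides vanish at $Z$. Therefore $|\nabla(\Psi-k\phi)|^2\le Q-2gY$ at $Z$, which implies
\[
kU\le\tfrac12Q-E\qquad\text{at }Z .
\]
Let $t>0$ be the vertical distance from $Z$ up to $\cS$. As $R\to\infty$ we have $t\to0$ and $U\to c$, while
\[
\tfrac12Q-E=t(b+o(1)),\qquad k=\Psi/\phi=t\big(c/(d+\ep)+o(1)\big).
\]
Thus $c^2/(d+\ep)\le b+o(1)$, which is false for large $R$.
\end{proof}

\subsection{Symmetry}

\begin{proposition}\label{p:sym}
After a translation, $\Psi$ is even in $X$, and $\Psi_X<0$ in $(\Omega\cup\cS)\cap\{X>0\}$.
\end{proposition}
\begin{proof}
Let $\Sigma_\lambda=\{X>\lambda,\ Y>0\}$. Suppose first that $u_\lambda\le0$ in $\Sigma_\lambda$ and $u_\lambda\not\equiv0$. By Lemma~\ref{l:touch}, $u_\lambda<0$ in $(\Omega\cup\cS)\cap\Sigma_\lambda$, and $u_\lambda$ is harmonic in $\Omega\cap\Sigma_\lambda$. We claim that
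\begin{equation}\label{plane}
\Psi_X<0\ \text{ on }(\Omega\cup\cS)\cap\{X=\lambda\},\qquad\Psi_{XY}(\lambda,0)<0 .
\end{equation}
At points of $\Omega$ this is Hopf's lemma. At a point $Z\in\partial\Omega$ with $X=\lambda$, the analytic continuation of $u_\lambda$ from $\Omega\cap\Sigma_\lambda$ is odd in $X-\lambda$. Its derivatives of order at most two thus vanish at $Z$, except possibly for $2\Psi_X$ and $2\Psi_{XY}$.

On the bed $\Psi_X=0$, so Lemma~\ref{l:corner} gives $\Psi_{XY}\ne0$, and the sign is that of $u_\lambda$. If $Z\in\cS$ and $\Psi_X(Z)=0$, then the tangent at $Z$ is horizontal. Differentiating $E$ along $\cS$ then gives $\Psi_{XY}(Z)=0$, which contradicts Lemma~\ref{l:corner}. Finally, $\Psi_X(Z)>0$ is incompatible with $u_\lambda\le0$. This proves \eqref{plane}.

The function $u_\lambda$ vanishes on $\partial\Sigma_\lambda$ and at infinity. So Lemma~\ref{l:far} gives $u_\lambda\le0$ in $\Sigma_\lambda$ for $\lambda\ge R$. Let $\lambda_0$ be the least number such that this inequality holds for all $\lambda\ge\lambda_0$. It is finite, since otherwise $\Psi$ would be monotone in $X$ with equal limits, and hence laminar.

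Suppose that $u_{\lambda_0}\not\equiv0$. There are $\lambda_j\uparrow\lambda_0$ such that $u_{\lambda_j}/\phi$ has a positive maximum over $\Sigma_{\lambda_j}$, at a point $Z_j\in\Omega$. By Lemma~\ref{l:far} we may assume that $Z_j\to Z\in\overline\Omega$. Then $u_{\lambda_0}(Z)=0$, so $Z\in\partial\Sigma_{\lambda_0}$.

If $Z$ lies on the bed with $X>\lambda_0$, then $\partial_Yu_{\lambda_0}(Z)<0$ by Hopf's lemma. This gives $u_{\lambda_j}(Z_j)<0$ for large $j$. If $Z$ lies on $X=\lambda_0$, then \eqref{plane} shows that $\Psi$ is nonincreasing in $X$ near $Z$. This gives $u_{\lambda_j}(Z_j)\le0$. Both conclusions are absurd, so $u_{\lambda_0}\equiv0$.

A second axis of symmetry would make the wave periodic. Hence \eqref{plane} holds for every $\lambda>\lambda_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qual}]
Center the wave at $X=0$. By uniqueness of the conformal map, $\xi$ is odd and $\eta$ is even in $x$. By injectivity, $\xi>0$ for $x>0$. Since $\Psi_X=V=sw'/|z'|$ on $\Gamma$, we have $w'<0$ for $x>0$. The remaining assertions are Proposition~\ref{p:super}.
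\end{proof}

From now on all waves are centered, with crest $Z_c=(0,H)$. Every nonempty horizontal section of $\Omega$ is an interval centered on the axis $X=0$. Each horizontal line meets $\cS\cap\{X\ge0\}$ at most once.

\subsection{Uniqueness}

\begin{lemma}[Arches]\label{l:arch}
Let $O=\Omega_1\cap\Omega_2$, where the two waves have the same crest $Z_c$ and may coincide. Let $v\in C(\overline O)$ be harmonic in $O$ and even in $X$. Suppose that $v(Z_c)=0$, and that $v>0$ on the axis just below $Z_c$. Assume also that one of the following holds:
\begin{enumerate}[label=\rm(\roman*)]
\item $v\le0$ on the bed and $\limsup_{|X|\to\infty}v\le0$;
\item $v>0$ on the bed and $\liminf_{|X|\to\infty}v>0$.
\end{enumerate}
Then there is a simple arc $\cA$ from a point $(0,Y_0)\in O$ to a point of $\partial O\cap\{X>0,\,Y>0\}$, otherwise contained in $O\cap\{X>0\}$, such that $v>0$ on $\cA$ and on $\{0\}\times[Y_0,H)$.
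\end{lemma}
\begin{proof}
Let $I=\{0\}\times(Y_1,H)$ be the maximal segment of this form in $O$ on which $v>0$. Let $D$ be the component of $O\cap\{v>0\}$ that contains $I$. It is symmetric about the axis.

We claim that $D$ meets the axis only in $I$. Otherwise $v(0,Y_1)=0$, and $D$ contains a simple arc from $I$ to a point of the axis below $Y_1$ which lies in $X>0$ except for its ends. This arc and its mirror image enclose $(0,Y_1)$. The enclosed region lies in $O$, because the horizontal sections of $O$ are intervals. This contradicts the minimum principle.

Next, $\overline D$ contains a point of $\partial O\cap\{Y>0\}$ at which $v>0$. In case (i) this follows from the maximum principle in $D$. In case (ii), $v$ is positive on the connected set consisting of a thin layer along the bed and the part of $O$ where $|X|$ is large. If $D$ contains this set, the assertion is clear. If not, then $D$ is bounded and stays away from the bed, and the maximum principle applies again.

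Hence a simple polygonal path in $D$ leads from $I$ to a point of $\partial O\cap\{Y>0\}$ at which $v>0$. This point is not $Z_c$. Let $\cA$ be the part of the path after its last visit to the axis, reflected if necessary.
\end{proof}

\begin{proposition}\label{p:uniq}
Two solitary waves with the same data coincide.
\end{proposition}
\begin{proof}
The two waves have the same $g,\omega,Q$ and the same crest. The difference $v=\Psi_1-\Psi_2$ is even and harmonic in $O=\Omega_1\cap\Omega_2$, and it continues analytically across $Z_c$. If $v$ vanishes on the axis near $Z_c$, then it has zero Cauchy data there, and $\Psi_1\equiv\Psi_2$ by Lemma~\ref{l:touch}. Otherwise we may label the waves so that $v>0$ on the axis just below $Z_c$. We show that this is impossible.

On the bed $v=m(d_1)-m(d_2)$, and at infinity $v\to\Psi^{d_1}-\Psi^{d_2}$. Both waves are supercritical. So by Lemma~\ref{l:lam}, case (i) of Lemma~\ref{l:arch} holds if $d_1\le d_2$, and case (ii) holds if $d_1>d_2$. Let $\cA$ be the resulting arc. Since $v>0$ at its endpoint, that point lies on $\cS_2$.

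The arc $\cA$, the axis above it, and the part of $\cS_2$ between $Z_c$ and the endpoint of $\cA$ bound a Jordan domain $T\subset\Omega_2\cap\{X>0\}$. Near $Z_c$, this domain coincides with $\Omega_2\cap\{X>0\}$. We have $\Psi_2\le\Psi_1$ on $\partial T$, with strict inequality on $\partial T\setminus\cS_2$.

Let $\Psi_2^t(X,Y)=\Psi_2(X+t,Y)$. For each $(X,Y)\in\overline T$ there is $X'\ge X$ with $(X',Y)\in\partial T$. For $t\ge\max_{\overline T}X$, monotonicity therefore gives
\[
\Psi_2^t(X,Y)\le\Psi_2(X',Y)\le\Psi_1(X',Y)\le\Psi_1(X,Y).
\]
Let $t\ge0$ be the least number such that $\Psi_2^t\le\Psi_1$ on $\overline T$, and suppose that $t>0$. By minimality there is $Z\in\overline T$ with $\Psi_2^t(Z)=\Psi_1(Z)$ and $Z+(t,0)\in\overline{\Omega_2}$.

The second property excludes $Z\in\cS_2$. On the rest of $\partial T$ we have $\Psi_2^t\le\Psi_2<\Psi_1$. So $Z\in T$, and Lemma~\ref{l:touch} gives $\Psi_2^t\equiv\Psi_1$. This is false, because these two waves have different crests.

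Thus $t=0$. By evenness, $\Psi_2\le\Psi_1$ in a neighborhood of $Z_c$. Now Lemma~\ref{l:touch} gives $v\equiv0$, a contradiction.
\end{proof}

\section{Functional analytic formulation and linearized operators}\label{s:lin}

Let $\mathcal X$ and $\mathcal Y$ be the spaces of even functions in $W^{4,2}(\R)$ and $W^{3,2}(\R)$. We regard $w$ and $d$ as the unknowns, set $c^2=q^2+2g(H-d)$, and consider
\[
\mathscr G(w,d;g,\omega,q,H)=\big(\sF,\ w(0)+d-H\big)\in\mathcal Y\times\R .
\]
This map is real-analytic for $(w,d)\in\mathcal X\times\R$ with $c^2>0$. We fix a solitary wave and linearize about it.

\subsection{Decay and the Fredholm property}

\begin{lemma}\label{l:decay}
The function $\Psi_X$ and all derivatives of $w$ decay exponentially. In particular $w\in\mathcal X$.
\end{lemma}
\begin{proof}
Let $\chi=e^{-\mu X}\sin(\mu\phi)$, with $\mu>0$ so small that $\mu\cot(\mu(d+\ep))>b/c^2$. For large $R$, the functions $\chi$ and $\phi$ are positive and harmonic in $\overline\Omega\cap\{X\ge R\}$. By \eqref{robin}, both satisfy $\partial_nf>\sigma f$ on $\cS$ there.

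Choose $C$ with $v_0\le C\chi$ on $X=R$, and let $\delta>0$. The quotient $v_0/(C\chi+\delta\phi)$ vanishes on the bed and at infinity. It has no positive maximum in the interior or on $\cS$. So it is at most $1$. Letting $\delta\to0$ gives $0\le v_0\le C\chi$. Now use $w'=\Psi_X|z'|/s$ and interpolation.
\end{proof}

\begin{lemma}\label{l:fred}
The derivative $\mathscr G_{(w,d)}\colon\mathcal X\times\R\to\mathcal Y\times\R$ is Fredholm of index zero.
\end{lemma}
\begin{proof}
Let $f$ be an even Schwartz function. The symbol of $\Lambda$ is Lipschitz. So, after conjugation with the Sobolev weights, the Fourier kernels of $[\Lambda,f]$ and of multiplication by $f$ are bounded by $C(1+|k-l|)^{-2}(1+|l|)^{-1}$. These operators are thus Hilbert--Schmidt from $\mathcal X$ to $\mathcal Y$. Modulo compact operators, $\sF_w$ therefore equals $2s^2\Lambda-2bd$, and also $2(s^2/c^2)(c^2\Lambda-bd)$. The last operator is invertible, because $k\coth k\ge1>bd/c^2$.
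\end{proof}

\subsection{Nondegeneracy}

\begin{proposition}\label{p:nondeg}
The derivative $\mathscr G_{(w,d)}$ is invertible at every solitary wave.
\end{proposition}
\begin{proof}
Let $(\dot w,\dot d)$ lie in the kernel. A dot will denote the derivative at $\tau=0$ along $(w+\tau\dot w,d+\tau\dot d)$. The data, and hence $Q$, are held fixed.

By \eqref{Xi}, $\dot\Xi$ is real on $\partial\cR$. It vanishes at infinity, so $\dot\Xi=0$. Thus Bernoulli's condition $G^2=s^2|z'|^2$ holds to first order in $\tau$. Define a function on $\overline\Omega$ by
\[
v=\dot\psi-\Psi_X\dot\xi-\Psi_Y\dot\eta .
\]
This is the derivative of $\psi\circ z^{-1}$ at a fixed physical point, so it is harmonic and even. On $\cS$ we have $\dot\psi=0$, and so $v=s\,\dot z\cdot n$. The linearized Bernoulli condition reads $\nabla\Psi\cdot\nabla v+\dot z\cdot\nabla E=0$, that is,
\begin{equation}\label{robinv}
\partial_nv=\sigma v\quad\text{on }\cS .
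\end{equation}
At the crest $\dot\eta=\dot w(0)+\dot d=0$, so $v(Z_c)=\partial_nv(Z_c)=0$. On the bed $v=\dot d\,m'(d)$. Since $\dot\xi$ grows at most linearly, \eqref{zpsi} and Lemma~\ref{l:decay} give $v\to\dot d\,\partial_h\Psi^h|_{h=d}$ at infinity. By Lemma~\ref{l:lam}, each of $\pm v$ satisfies (i) or (ii) of Lemma~\ref{l:arch}.

The function $v$ continues analytically across $\cS$. Indeed, write $v\circ z=\re f$ locally, with $f$ holomorphic. Then \eqref{robinv} says that $\re(if'-\sigma|z'|f)=0$ on $\Gamma$, where the coefficient $\sigma|z'|$ is real-analytic. So $f$ extends, by Schwarz reflection and the solution of a linear ODE.

Suppose that $v\not\equiv0$. As in Proposition~\ref{p:uniq}, we may assume that $v>0$ on the axis just below $Z_c$. Lemma~\ref{l:arch} with $O=\Omega$ provides an arc $\cA$, and with it a Jordan domain $T$ as before. The function $v_0=-\Psi_X$ is positive on $\overline T\cap\{X>0\}$. We study the quotient $v/v_0$ on this set.

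We first check that $\partial_Xv_0(Z_c)>0$. If this derivative vanished, then differentiating \eqref{robin} along $\cS$ would give $\partial_X\partial_Yv_0(Z_c)=0$. Being odd, $v_0$ would vanish to third order at $Z_c$, contrary to Lemma~\ref{l:corner}. Hence $v_0\ge\delta X$ in $T$ near $Z_c$. There we also have $v\ge v(0,Y)-CX^2\ge-CX^2$, by evenness. So the lower limit of $v/v_0$ at $Z_c$ is nonnegative. Moreover $v>0$ on $\cA$ and on the rest of the axis in $\partial T$.

If $v/v_0$ had a negative infimum $-k$, it would therefore be attained in $T$ or at a point of $\cS\setminus\cA$ with $X>0$. The harmonic function $v+kv_0\ge0$ satisfies \eqref{robinv} and vanishes at that point. By the strong maximum principle or Hopf's lemma it would vanish identically, which is false on $\cA$. Thus $v\ge0$ in $T$, and by evenness in $\Omega$ near $Z_c$. But $v(Z_c)=\partial_nv(Z_c)=0$, which contradicts Hopf's lemma.

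So $v\equiv0$. Then $\dot d=0$, and $\im(\dot z/z')=0$ on $\partial\cR$. As $\dot z/z'$ grows at most linearly, it is constant, and $\dot z(0)=0$ gives $\dot z\equiv0$. The kernel is therefore trivial, and Lemma~\ref{l:fred} completes the proof.
\end{proof}

\begin{proposition}\label{p:open}
The set of data attained by solitary waves is open, and on it $(w,d)\in\mathcal X\times\R$ is an analytic function of the data.
\end{proposition}
\begin{proof}
The analytic implicit function theorem solves $\mathscr G=0$ for all nearby data. The original map $z$ is bi-Lipschitz on $\overline\cR$, since it is injective, $z'\neq0$, and $z'\to d$. The new map differs from it by a function with small Lipschitz constant, so it is bi-Lipschitz too.

Lemma~\ref{l:bab} now gives an even solitary wave. Its unique highest point must lie on the axis, so it has the prescribed data. By Proposition~\ref{p:uniq}, these local solutions agree where they overlap.
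\end{proof}

\section{Uniform regularity}\label{s:reg}

\begin{lemma}\label{l:lip}
For each $M$ there is $C$ such that $|w'|\le C$ for every solitary wave with $g,q,H,|\omega|\le M$ and $g,q\ge1/M$.
\end{lemma}
\begin{proof}
We have $0<w<H$, $d<H$ and $s\ge q$. So \eqref{bern} and \eqref{G} give
\begin{equation}\label{point}
|w'|\le|z'|\le C(1+I_2)\qquad\text{on }\Gamma .
\end{equation}
Replace $\varphi$ by $\varphi^2$ in \eqref{weak}, and use $|a(u,v)|\le C|u-v|$ and Young's inequality. Since $g\ge1/M$, we obtain
\[
\int\varphi^2I_2\,dx\le C\int\varphi^2\,dx+C\iint\frac{(\varphi(x)-\varphi(x'))^2}{(x-x')^2}\,dx\,dx' .
\]
Let $\varphi$ be the logarithmic cutoff which equals $1$ for $|x-x_0|\le\delta$ and $0$ for $|x-x_0|\ge\sqrt\delta$. This gives
\begin{equation}\label{cap}
\int_{x_0-\delta}^{x_0+\delta}I_2\,dx\le\frac{C}{\log(1/\delta)}\qquad\text{for all }x_0\in\R\text{ and }0<\delta<\tfrac12 .
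\end{equation}

Suppose that $1/\lambda_j:=\max|w_j'|\to\infty$ along a sequence of such waves, with the maximum attained at $x_j$. The functions $w_j(x_j+\lambda_jt)$ are bounded and $1$-Lipschitz, so a subsequence converges locally uniformly to some $\tilde w$. By dominated convergence, $\lambda_jI_2[w_j](x_j+\lambda_jt)$ converges boundedly to
\begin{equation}\label{Itilde}
\tilde I_2(t)=\frac1\pi\int\frac{(\tilde w(t)-\tilde w(t'))^2}{(t-t')^2}\,dt' .
\end{equation}
By \eqref{cap}, $\tilde I_2=0$ almost everywhere. So $\tilde w$ is constant, and $\tilde I_2(0)=0$. But \eqref{point} at $x_j$ gives $1\le C\tilde I_2(0)$.
\end{proof}

\begin{proposition}[Compactness]\label{p:closed}
Suppose that the data of a sequence of solitary waves converge to $(g,\omega,q,H)$, with $g,q,H>0$, and that $\limsup d_j<H$. Then there is a solitary wave with data $(g,\omega,q,H)$.
\end{proposition}
\begin{proof}
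By Lemmas~\ref{l:lip} and \ref{l:reg}, the $w_j$ are bounded in every $C_b^k$. After extraction, $w_j\to w$ in $C^k_{\rm loc}$ for all $k$, and $d_j\to d\in[0,H)$. The limit $w\ge0$ is even and nonincreasing for $x>0$, and $w(0)=H-d>0$. The identities $\sF=0$, $G=s|z'|$, \eqref{mom} and \eqref{weak} pass to the limit.

\emph{Step 1: decay.} Let $k=\lim_{x\to\infty}w$, and suppose that $k>0$. Sending $x\to\infty$ in \eqref{F} and in \eqref{mom} gives
\[
c^2-bd=\tfrac32gk+\omega^2\big(\tfrac12dk+\tfrac16k^2\big),\qquad c^2-bd=gk+\omega^2\big(\tfrac13dk+\tfrac1{12}k^2\big).
\]
These are incompatible. So $w\to0$ at infinity, and by interpolation so do its derivatives.

\emph{Step 2: the depth is positive.} Suppose that $d=0$. If $\omega\le0$, then \eqref{G} gives $s|z'|=G\le0$ on $\Gamma$. Then $w'\equiv0$, which is false. So $\omega>0$. By Lemma~\ref{l:hol}, the functions $W_j(x,0)$ converge locally uniformly to
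\[
W_0=c-\frac{K*p(w)}{K*w}=-\frac{\omega m_2}{2m_1}<0 .
\]
We claim that $W_0^2\ge c^2$.

Each $W_j$ extends by reflection to the strip $|y|<1$, and $|W_j+\omega_jw_j|=s_j$ on $\Gamma$. So the $W_j$ are uniformly bounded. Write $V_j$ for the vertical velocity on $\Gamma$, which is odd and is negative for $x>0$. By the Cauchy--Riemann equations,
\[
\partial_xW_j(x,0)=-(K*V_j)(x)=\int_0^\infty\big(K(x-t)-K(x+t)\big)|V_j(t)|\,dt .
\]
Thus $W_j(\cdot,0)$ is increasing for $x>0$. Integrating in $x$ gives $\int_0^\infty\tanh(\pi t/2)|V_j(t)|\,dt\le C$, and hence $\int V_j^2\le C$.

On $\Gamma$ we have $\re W_j^2=|W_j|^2-2V_j^2\ge c_j^2-Cw_j-2V_j^2$. The Poisson formula for the strip $|y|<1$, with kernel $K_0(t)=\frac12\sech(\pi t/2)$, yields
\[
c_j^2-W_j(x,0)^2\le K_0*(Cw_j+2V_j^2).
\]
Integrate over $(-R,R)$ and let $j\to\infty$. By Step 1, $\int_{-R}^R(c^2-W_0^2)\,dx\le o(R)$ as $R\to\infty$. The function $W_0$ is even, negative, and nondecreasing for $x>0$. So $c^2-W_0^2$ is nondecreasing in $|x|$, and the claim follows.

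When $d=0$ we have $2cp(t)-r(t)=L(t)+2gt^2$. So Lemma~\ref{l:hol} gives
\begin{equation}\label{neg}
K*\big(L(w)+2gw^2\big)=(c^2-W_0^2)\,K*w\le0 .
\end{equation}
On the other hand, take $\varphi=\min\{1,(2-|x|/R)_+\}$ in \eqref{weak}. Since $\int|w(x)-w(x-t)|\,dx\le2H|t|$, the right side is $O(1/R)$. The same bound shows that $I_2$ is integrable. Also $L(w)\ge c^2w\ge0$ for large $|x|$. Letting $R\to\infty$, we find that $w$ is integrable and
\[
\int L(w)\,dx=g\int I_2\,dx\ge0 .
\]
So the left side of \eqref{neg} has positive integral. This contradiction shows that $d>0$.

\emph{Step 3: the limit is embedded.} By reflection and Hurwitz's theorem, $z$ is injective with $z'\ne0$ in the strip $|y|<1$.

If $\omega\ge0$, then $s|z'|=G\ge cd>0$ on $\Gamma$ by \eqref{G}. If $\omega<0$, then $\Theta\ge0$ by Lemma~\ref{l:pos}. This function is superharmonic by \eqref{Theta}, and it is positive at infinity. At a zero of $z'$ on $\Gamma$ we would have $\Theta=\Theta_y=0$, contrary to Hopf's lemma. So $z'\ne0$ on $\overline\cR$ in either case.

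Suppose that $z(x_1+i)=z(x_2+i)$ with $0\le x_1<x_2$. Then $w$ is constant on $[x_1,x_2]$, so $z'$ is real and nonzero there, which is absurd. Next, $\xi\ge0$ for $x>0$. At a zero of $\xi$ on $\Gamma$ with $x>0$, Hopf's lemma would give $\xi_y<0$, whereas $\xi_y=-w'\ge0$. By symmetry, $z$ is therefore injective on $\Gamma$. Finally, a point of $\Gamma$ cannot have the same image as a point of the strip $|y|<1$, since $z$ is open and injective in that strip.

Lemma~\ref{l:bab} now gives a solitary wave, and it has the stated data.
\end{proof}

\section{Existence results}\label{s:exist}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sP$ be the set of data with $g,q,H>0$ that satisfy \eqref{crit}. It is connected, since \eqref{crit} is a lower bound on $\omega$ by a continuous function of $(g,q,H)$. Let $\sP_0$ be the set of data attained by solitary waves. It is contained in $\sP$ by Proposition~\ref{p:nec}, nonempty by \ref{q:exist}, and open by Proposition~\ref{p:open}.

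Let a sequence in $\sP_0$ converge to $(g,\omega,q,H)\in\sP$. If $d_j\to H$ along a subsequence, then $c_j\to q$. The inequalities $b_jd_j<c_j^2$ then give $(g+\omega q)H\le q^2$, which is false. So Proposition~\ref{p:closed} applies, and $\sP_0$ is closed in $\sP$. Hence $\sP_0=\sP$.

Uniqueness and analyticity are Propositions~\ref{p:uniq} and \ref{p:open}. If the data tend to a point where equality holds in \eqref{crit}, then no wave has the limiting data. So Proposition~\ref{p:closed} forces $H_j-d_j\to0$.
\end{proof}

\subsection{The limit of weak gravity}
We now prove Theorem~\ref{thm:tower}. By scaling we may take $\omega=q=1$, so that $\rho=2$ and $4N<H<4N+4$. Consider the waves along a sequence $g_j\to0$. It is enough to prove the conclusion along a subsequence, so we extract freely.

The functions $w_j$ and $W_j$ are uniformly bounded, and $s_j\to1$ uniformly. The estimate \eqref{point} still holds, but \eqref{cap} does not. In its place we use the holomorphic function
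\[
\cQ=iW_\zeta z'+\tfrac12z'^2=i(c-W)z''-i\big(\cD p(w)\big)'+\tfrac12z'^2 .
\]
Differentiating $W+w=s\overline{z'}/|z'|$ along $\Gamma$, and recalling that $W$ and $z'$ are real on $B$, we find
\begin{equation}\label{Qbc}
\im\cQ=-gw'|z'|/s\ \text{ on }\Gamma,\qquad\re\cQ=\tfrac12z'^2\ \text{ on }B .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
\emph{Step 1: blow-up limits.} Let $\lambda_j\to0$. Suppose that the functions $w_j(x_j+\lambda_jt)$ are locally uniformly Lipschitz, either on $\R$ or on $\R\setminus\{0\}$. By Lemma~\ref{l:reg} they converge there in $C^k_{\rm loc}$, to a function $\tilde w$ which we assume is not constant.

Up to horizontal translations, the maps $z_j(x_j+i+\lambda_j\zeta)$ converge to a holomorphic function $\tilde z$ on the lower half-plane. Its imaginary part is, up to a constant, the Poisson extension of $\tilde w$. The convergence is smooth up to the boundary, except possibly at $0$. By \eqref{G}, $|\tilde z'|=\frac12\tilde I_2>0$ on the boundary, with $\tilde I_2$ as in \eqref{Itilde}. So the rescalings of $W_j$ and $\lambda_j^2\cQ_j$ also converge up to the boundary, to limits $\tilde W$ and $\tilde\cQ$. On the boundary, $|\tilde W+\tilde w|=1$, and $\tilde\cQ$ is real by \eqref{Qbc}.

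If $\tilde\cQ\equiv0$, then $\tilde W=\frac i2\tilde z+\text{const}$. The condition $|\tilde W+\tilde w|=1$ then says that the boundary curve lies on a circle of radius $2$.

\emph{Step 2: concentration occurs only at the crest.} We claim that
\begin{equation}\label{scale}
\min(|x|,1)\,|w_j'(x)|\le C .
\end{equation}
Otherwise let $x_j>0$ maximize the left side, with maximum $M_j\to\infty$, and put $\lambda_j=1/|w_j'(x_j)|$. The rescaled functions are nonincreasing and $2$-Lipschitz on $|t|\le M_j/2$. So $\tilde w$ is monotone and nonconstant on $\R$, with bounded derivatives of all orders.

The function $\tilde\cQ$ is bounded and is real on $\R$, hence constant. It tends to zero along the imaginary axis, by interior gradient estimates for bounded harmonic functions. So $\tilde\cQ\equiv0$. The boundary curve is thus an arc of a circle with monotone height, and it has finite length. But $\tilde w$ has different limits at $\pm\infty$, so $|\tilde z'(t)|=\frac12\tilde I_2(t)\ge\delta/t$ for large $t$. This contradiction proves \eqref{scale}.

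\emph{Step 3: every bubble is a disk.} Take $x_j=0$ and any $\lambda_j\to0$ for which $\tilde w$ is not constant. We call such a limit a \emph{bubble}. By \eqref{scale} and Lemma~\ref{l:reg}, $|\tilde w^{(k)}(t)|\le C_k|t|^{-k}$. The function $\tilde w$ is even, and monotone for $t>0$. So its dilates converge to constants as the dilation factor tends to $0$ or $\infty$.

Hence $\zeta\tilde z'$ and $\zeta^2\tilde\cQ$ tend to zero as $\zeta\to0$ and as $\zeta\to\infty$. By reflection and Liouville's theorem, $\tilde\cQ\equiv0$. By symmetry, the circle in Step 1 is centered on the axis. Both ends of the descending arc $\tilde z((0,\infty))$ lie on the axis, because $\zeta\tilde z'\to0$. So this arc is a semicircle of radius $2$.

Bubbles whose scales have ratio tending to $0$ or $\infty$ occupy disjoint ranges of height, each of length $4$. We may therefore choose a family of bubbles with scales $\lambda_j^1\ll\dots\ll\lambda_j^{N'}\ll1$ which cannot be enlarged along any subsequence. Here $0\le N'\le H/4$.

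\emph{Step 4: the necks are short.} Let $\mu_j(\tau)=e^\tau|w_j'(e^\tau)|$ for $\tau\le0$, and $\mu_j(\tau)=0$ for $\tau>0$. Then $\mu_j\le C$ by \eqref{scale}, and $\int\mu_j\le H$ by monotonicity. Let
\[
A_j(R)=\{\tau\le-R:\ |\tau-\log\lambda_j^l|\ge R\ \text{ for }1\le l\le N'\}.
\]
By maximality of the family, $\limsup_j\sup_{A_j(R)}\mu_j\to0$ as $R\to\infty$.

We now estimate $I_2$ in the variable $\tau=\log x$, using evenness, the bound $J\le1/(\pi t^2)$, and
\[
\big(w_j(e^\tau)-w_j(e^{\tau'})\big)^2\le|\tau-\tau'|\,\Big|\int_\tau^{\tau'}\mu_j^2\Big|\qquad(\tau,\tau'\le0).
\]
For $\tau\le-1$, the estimate \eqref{point} then gives
\[
e^\tau|z_j'(e^\tau+i)|\le Ce^\tau+C(\kappa*\mu_j^2)(\tau),\qquad\text{where }\kappa(\tau)=\int_{|\tau|}^\infty\frac{t\,dt}{\sinh^2(t/2)} .
\]
The kernel $\kappa$ is integrable. So the part of the surface on which $\log x\in A_j(2R)$ has length at most
\[
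Ce^{-2R}+C\sup_{A_j(R)}\mu_j+C\int_{|\tau|\ge R}\kappa\,d\tau .
\]
This tends to zero as $j\to\infty$ and then $R\to\infty$. In this double limit, the arc $z_j([0,e^{-2R}]+i)$ therefore converges to a chain of $N'$ consecutive semicircles descending from $Z_c$.

Let $w_*$ be the limit of $w_j$ on $x\ne0$, and let $d_*=\lim d_j$. We have shown that
\[
H_*:=d_*+w_*(0+)=H-4N' .
\]

\emph{Step 5: the base has height at most $4$.} We may assume $H_*>0$. Then the limit $z_*$ of $z_j$ is conformal in $\cR$, and $|z_*'|=G_*>0$ on $\Gamma\setminus\{i\}$. The limit $\cQ_*$ is bounded away from $\zeta=i$ and is real on $\Gamma\setminus\{i\}$. As in Step 3, $\cQ_*=o(|\zeta-i|^{-2})$ near $i$.

The reflection of $\cQ_*$ across $\Gamma$ is even in $\zeta-i$, so its singularity is removable. It is thus bounded on the strip $0<y<2$, and by \eqref{Qbc} its real part is nonnegative on both sides. Hence $\re\cQ_*\ge0$. On the axis, this gives
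\[
U_Y=\tfrac12+\cQ_*/z_*'^2\ge\tfrac12\qquad\text{for }0<Y<H_* .
\]
The function $W_*$ is bounded, and $|W_*+w_*|=1$ on $\Gamma\setminus\{i\}$. So $\limsup U\le1$ as $Y\uparrow H_*$. Therefore $U\le1-\frac12(H_*-Y)$ on the axis. By \eqref{zpsi}, $\psi_*\to0$ at $i$, and so
\[
0\le\lim m_j=\int_0^{H_*}U\,dY\le H_*-\tfrac14H_*^2 .
\]
Thus $0\le H-4N'\le4$, which forces $N'=N$.

For fixed $R$, the part of the surface with $|x|\ge e^{-2R}$ lies below $Y=H_*+o(1)$. The theorem now follows from Step 4 and symmetry.
\end{proof}

\end{document}
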